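\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
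\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tD}{\widetilde D}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Log Calabi-Yau mirror algebras from naive counts of disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keel, White and Yu construct a mirror algebra from virtual counts of non-archimedean disks, for log Calabi-Yau pairs in characteristic zero with maximal boundary, a minimal model and a proper exhaustion. We show that for algebraic pairs one can dispense with all four hypotheses, and with the virtual class. Disks with irreducible domain define an associative algebra with non-negative integer structure constants. It is their algebra when the interior contains no complete rational curves. For affine log Calabi-Yau varieties with canonical singularities, the multiplication is polynomial and independent of the resolution. For maximal Calabi-Yau degenerations the generic fibre of the mirror family is normal, whether or not the model is almost minimal.
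\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements of main results}

The mirror of a log Calabi-Yau variety should be the spectrum of a ring with a distinguished basis, containing one theta function for each integer point of the essential skeleton \cite[Conjecture 0.6]{GHK}. To construct it one has to define structure constants and prove that they are associative. Keel, White and Yu do this in \cite[Theorem 1.11]{KWY} by counting non-archimedean disks. They work in characteristic zero, and assume that the variety has maximal boundary, a minimal model and a proper exhaustion. If the variety contains complete rational curves, their disks may carry bubbles. The counts are then virtual, and a priori only rational numbers.

Here we show that the disks without bubbles already define an associative product, in much greater generality. Throughout, $k$ is an algebraically closed field of any characteristic.

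\begin{assumption}\label{ass:main}
Let $Y$ be a smooth irreducible variety of dimension $n\ge1$, projective over an affine variety $S$. Let $D=\sum_{i\in I}D_i$ be an snc divisor such that every non-empty intersection of components is irreducible (this always holds after blowing up strata). Let $W$ be an effective $\bbQ$-divisor supported on $D$. We assume that $K_Y+D-W$ is nef or anti-nef over $S$. We put $U\coloneqq Y\setminus D$.
\end{assumption}

The log Calabi-Yau case is $K_Y+D\equiv W$. We have three examples in mind.

\begin{example}[Log canonical Calabi-Yau pairs]
Let $(X,\Delta)$ be log canonical and projective over $S$, with $K_X+\Delta\equiv0$. Let $(Y,\Delta_Y)$ be its crepant pullback to a log resolution. Take $D$ containing the support of $\Delta_Y$, and $W=D-\Delta_Y$. The index and the dimension of the dual complex are arbitrary.
\end{example}

\begin{example}[Affine log CYs with canonical singularities]\label{ex:affine}
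Let $k$ have characteristic zero. Let $U'$ be an affine variety with canonical singularities, whose canonical sheaf is generated by a form $\omega$ having at worst simple poles on every birational model. Let $Y'$ be a normal projective compactification and $Y\to Y'$ a log resolution. Take for $D$ the preimage of $Y'\setminus U'$ together with the zeros of $\omega$. Put $W=\dv(\omega)+D$, and let $S$ be a point.
\end{example}

\begin{example}[Compact CY degenerations]\label{ex:CYD}
Let $k$ have characteristic zero and let $n\ge2$. Let $S$ be a smooth curve and let $Y\to S$ have connected fibres. Let $D$ be the support of one fibre, cut out by a function on $S$, and suppose $K_Y+D\sim W$ with $W$ integral.
\end{example}

\begin{notation}
A component of $D$ is \emph{essential} if it does not appear in $W$. The essential dual fan $\Sigma$ in $\bbR^I$ has a cone spanned by $\{e_i\}_{i\in J}$ for each set $J$ of essential components with non-empty intersection. We write $\Sk(U,\bbZ)$ for its integer points. Let $\NE(Y)$ be the monoid of numerical classes of effective $1$-cycles contracted in $S$, and $R\coloneqq\bbZ[\NE(Y)]$, with basis $t^\beta$. Fix an ample divisor $H$. The ideal $\fa_m\subset R$ spanned by the $t^\beta$ with $\beta\cdot H\ge m$ has finite corank.
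\end{notation}

As a module, the mirror algebra is $A\coloneqq\bigoplus_{P\in\Sk(U,\bbZ)}R\cdot\theta_P$. Its product is
\begin{equation}\label{eq:product}
\theta_{P_1}\cdot\theta_{P_2}\coloneqq\sum_{Q,\beta}\chi(P_1,P_2,Q,\beta)\,t^\beta\theta_Q,
\end{equation}
with the following structure constants.

\begin{construction}\label{const:chi}
An \emph{arc} is a map $\Spec K[[z]]\to Y$, for a field $K\supset k$. Its \emph{contact} is the vector in $\bbN^I$ of its orders along the $D_i$. The arcs of contact $P\in\Sk(U,\bbZ)$ form an irreducible subset of the arc scheme. Let $\gamma_P$ be its generic point, with residue field $\kappa_P$. An arc lying over $\gamma_P$ is called \emph{generic of contact $P$}.

Let $V\supset k$ be a complete discrete valuation ring with residue field $\kappa_V$. A \emph{wedge} over $V$ is a $k$-morphism $f$ to $Y$ from the complement of the closed point in $\Spec V[[z]]$. We think of it as a map from the open unit disk over $\Frac V$. It has a \emph{germ} $f_a$ at each $a\in\fm_V$, which is an arc in the variable $z-a$. Its \emph{boundary} $\bar f$ is the arc that extends its restriction to $\Spec\kappa_V((z))$. To get its \emph{class} in $\NE(Y)$, resolve $f$ by blowing up points and push forward the exceptional part of the special fibre, with multiplicities (see Lemma \ref{lem:class}).

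A \emph{disk of type} $(P_1,P_2,Q,\beta)$ is a wedge $f$ of class $\beta$, together with $0\ne s\in\fm_V$, such that
\begin{enumerate}
\item $f^{-1}(D)\subset\{z(z-s)=0\}$, and the germs $f_0,f_s$ have contact $P_1,P_2$;
\item the boundary $\bar f$ is generic of contact $Q$.
\end{enumerate}
A disk is \emph{primitive} if it is not pulled back from another disk along a non-surjective local homomorphism $V'\to V$. If $\beta\cdot(K_Y+D-W)=0$ we define
\[
\chi(P_1,P_2,Q,\beta)\coloneqq\sum \ord_V(s)\cdot[\kappa_V:\kappa_Q],
\]
the sum being over isomorphism classes of primitive disks of this type. For other $\beta$ we put $\chi=0$.
\end{construction}

The weight of a disk is the degree of $V$ over a copy of $\kappa_Q[[s]]$. So $\chi$ is a naive count of disks with a given generic boundary condition. For example, on $(\bbP^1,0+\infty)$ the disk $u(z)\,z/(z-s)$, with $u$ a generic unit, gives the relation $\theta_{e_0}\theta_{e_\infty}=t^{[\bbP^1]}$.

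\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:main}, each $\chi(P_1,P_2,Q,\beta)$ is a non-negative integer. For every $m>0$ the product \eqref{eq:product} makes $A/\fa_mA$ a finitely generated commutative and associative $R/\fa_m$-algebra, with unit $\theta_0$. The ring $A/\fa_1A$ is the Stanley--Reisner ring of $\Sigma$.
\end{theorem}

These algebras are free as modules, so they define a flat formal family over $\widehat R\coloneqq\varprojlim R/\fa_m$. It extends the construction of Keel, White and Yu in the following sense.

\begin{theorem}\label{thm:compare}
Suppose $k$ has characteristic zero and $K_Y+D\sim W$ with $W$ integral. Suppose the completion of $(Y,D)$ along a fibre of $Y\to S$ satisfies \cite[Assumption 1.1]{KWY} and has essential dual fan $\Sigma$. Then for non-zero $P_1,P_2$, the constant $\chi(P_1,P_2,Q,\beta)$ is the number of maps with irreducible domain in a suitable geometric fibre of the map $\Phi$ of \cite[Construction 1.10]{KWY}. In particular, if $U$ contains no complete rational curves, then $A$ is the mirror algebra of \cite{KWY}, with curve classes pushed forward to $\NE(Y)$.
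\end{theorem}

The fibre is specified in Section \ref{sec:compare}. In the last two examples we can say more.

\begin{theorem}\label{thm:affine}
In Example \ref{ex:affine} the sums \eqref{eq:product} are finite, and $A$ is a finitely generated $R$-algebra. The algebra $A\otimes_R\bbZ[\NE(Y')]$, with its theta basis, is independent of the resolution.
\end{theorem}

This is the assertion of \cite[Conjecture 1.18]{KWY}, with naive counts in place of virtual ones. In Example \ref{ex:CYD}, the order of contact with the scheme-theoretic fibre grades $\widehat A\coloneqq A\otimes_R\widehat R$, and each graded piece has finite rank.

\begin{theorem}\label{thm:fibres}
In Example \ref{ex:affine} or \ref{ex:CYD}, suppose that $(Y,D)$ has maximal boundary, and has a minimal model over $S$ as in \cite[Assumption 3.1]{KWY}. Then the generic fibre of $\Spec A\to\Spec R$, respectively of $\Proj\widehat A\to\Spec\widehat R$, is normal, Gorenstein, $K$-trivial and log canonical. In Example \ref{ex:affine}, every geometric fibre of characteristic zero is Gorenstein, $K$-trivial and semi-log-canonical, of dimension $n$.
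\end{theorem}

For comparison, \cite[Theorem 1.12]{KWY} requires $U'$ to be smooth, and the normality in \cite[Theorem 1.14]{KWY} requires an almost minimal model.

\begin{remark}
We note three things that are not proved here. First, our base $S$ is a variety, whereas \cite{KWY} allows a formal base. Second, when $U$ contains complete rational curves we say nothing about the virtual constants. We expect them to differ from ours by a change of coordinates. Third, for singular $U'$ we prove normality of the generic fibre only, not of every fibre over the structure torus.
\end{remark}

Let us sketch the proof of associativity, which replaces the properness theorems of \cite{KWY} by a dimension count. We cut a disk into its germs at the finitely many points where it leaves a small affine open set. Configurations of such germs form a scheme of finite type, up to a factor $\bbA^\infty$. The dimension of a configuration is governed by a non-negative \emph{defect} of its germs, which vanishes exactly on the arcs $\gamma_P$. So when two marked points collide in codimension one, the result is again some $\gamma_Q$, and $\chi$ is the multiplicity of this collision. With three marked points, the two bracketings compute the multiplicity of the same two-dimensional local ring.

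\medskip\noindent\textbf{Related works.}
Keel and Yu \cite{KY} obtained naive structure constants for smooth affine varieties containing a torus. Gross and Siebert \cite{GS} construct a mirror algebra in characteristic zero when $\pm(K_Y+D)$ is nef or $K_Y+D\equiv W$. Their constants are virtual; see \cite{Johnston} for a comparison with \cite{KY}.

The closest method to ours is due to Budur \cite{Budur}. He multiplies classes of contact loci by letting formal loops collide, using the factorization structure of Kapranov and Vasserot \cite{KV} and the finite-dimensional models of Drinfeld \cite{Drinfeld}. He also extracts wedges from these collisions. For complex projective snc pairs with $K_Y+D$ trivial and $D$ supporting an ample divisor, this gives a mirror algebra with a theta basis, without curve classes. When the boundary is maximal and the mirror is smooth, he identifies it with a specialization of the Gross--Siebert algebra. We use the same ideas, though none of his results. What we add is to let a disk leave the affine open set at further, unmarked points. This produces the curve classes and removes the need for $U$ to be affine.

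\section{Arcs and disk classes}\label{sec:arcs}

Fix a separating transcendence basis $x=(x_1,\dots,x_n)$ of $k(Y)$ and a primitive element $y\neq0$, with irreducible equation $p(x,y)=0$. Put $p_y=\partial p/\partial y$. Choose a polynomial $g$ divisible by $x_1\cdots x_n\,y\,p_y$ such that
\[U_0\coloneqq\{p=0,\ g\ne0\}\]
is a dense open subset of $U$. The components of $Y\setminus U_0$ are the $D_i$ and finitely many further prime divisors $E_j$. We call their linear combinations \emph{divisors off $U_0$}. We take $U_0$ so small that a class in $\NE(Y)$ is determined by its intersection numbers with these divisors. One of them is
\[G\coloneqq\dv(d\log x_1\wedge\dots\wedge d\log x_n)+D-W,\]
which represents $K_Y+D-W$. All arcs below send the generic point into $U_0$. For a divisor $F$ we write $P(F)\coloneqq\ord_{\gamma_P}F$.

Let $\alpha$ be an arc, and let $K_r$ be the field of definition of the jet $\alpha\bmod z^r$. We put
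\[
\codim\alpha\coloneqq\lim_{r\to\infty}(nr-\trdeg_kK_r)\in\bbN\cup\{\infty\},\qquad
\df(\alpha)\coloneqq\codim\alpha-\ord_\alpha(D-W).
\]
Let $\gamma_{E_j}$ be the generic point of the set of arcs centered on $E_j$.

\begin{lemma}\label{lem:defect}
We have $\df(\alpha)\ge0$, with equality if and only if $\alpha$ is generic of contact $P$ for some $P\in\Sk(U,\bbZ)$. If $\alpha$ is centered on $U\setminus U_0$ then $\df(\alpha)\ge1$, with equality if and only if $\alpha$ lies over some $\gamma_{E_j}$.
\end{lemma}
\begin{proof}
In \'etale coordinates adapted to $D$, the arcs with the same contact as $\alpha$ form an irreducible locus of codimension $\ord_\alpha D$. So $\df(\alpha)$ is the codimension of $\alpha$ in this locus, plus $\ord_\alpha W$. The second statement holds because the arcs centered on $E_j$ form an irreducible locus of codimension one.
\end{proof}

The next lemma is a form of the change of variables formula of \cite{DL}.

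\begin{lemma}\label{lem:change}
Write $\alpha^*x_i=z^{m_i}u_i$ with $u_i\in K[[z]]^\times$. Then
\[\lim_{r\to\infty}\big(\trdeg_k k(u\bmod z^r)-nr\big)=-\df(\alpha)-\ord_\alpha G.\]
\end{lemma}
\begin{proof}
We may take $K$ algebraically closed. Choose \'etale coordinates $w$ near the center of $\alpha$, and let $J$ be the matrix $z^{-m_i}\,\partial x_i/\partial w_j$ along $\alpha$. The right hand side equals $-\codim\alpha-\ord\det J$. Choose $\ell\ge0$ with $z^\ell K[[z]]^n\subset JK[[z]]^n$, and let $r\gg\ell$.

By Hensel's lemma, the truncation of $u$ modulo $z^{r+\ell}$ comes from an arc $\alpha'\equiv\alpha\bmod z^r$. The $y$-coordinate of $\alpha'$ is one of finitely many roots of $p$, so its coefficients are algebraic over $k(u\bmod z^{r+\ell})$. Hence $K_r$ is algebraic over that field.

Write $\alpha^*w=w_r+z^r\delta$, with $w_r$ polynomial of degree less than $r$. Let $\alpha_r\equiv\alpha$ be the $K_r$-arc with coordinates $w_r$, and $J_r$ the corresponding matrix. By Taylor's formula, $u$ is congruent modulo $z^{r+\ell}$ to $z^rJ_r\delta$ plus a vector defined over $K_r$. So the transcendence degree of $u\bmod z^{r+\ell}$ over $K_r$ is at most
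\[\dim_K\big(J_rK[[z]]^n/z^\ell K[[z]]^n\big)=n\ell-\ord\det J.\]
If $\codim\alpha$ is finite then for large $r$ the coefficients of $\delta$ are algebraically independent over $K_r$, and we have equality. The formula follows in both cases.
\end{proof}

\begin{lemma}\label{lem:class}
Let $f$ be a wedge of class $\beta$, and $F$ a divisor that does not contain the generic point of $\bar f$. Then
\[\deg f^*F=\ord_{\bar f}F+\beta\cdot F,\]
where the degree counts the points of the open disk with multiplicity. We have $\beta=0$ if and only if $f$ extends over the closed point.
\end{lemma}
\begin{proof}
The composition of $f$ with $Y\to S$ extends over the closed point, since $S$ is affine. So $\bar f$ exists, and $f$ extends to a morphism $\tilde f\colon X\to Y$ on an iterated blowup $X$ of closed points. The special fibre of $X$ over $V$ is $\Gamma_0+\Gamma$, with $\Gamma_0=\Spec\kappa_V[[z]]$ and $\Gamma$ effective and exceptional. Spreading out and specializing the cycle $\tilde f_*\Gamma$ gives the class $\beta\in\NE(Y)$.

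The principal divisor $\Gamma_0+\Gamma$ has degree zero on each exceptional curve. So its intersection number with $\tilde f^*F$ is $\deg f^*F$, which is the formula. If $\beta=0$ then $\tilde f$ contracts the connected curve $\Gamma$ to a point. Thus $\tilde f$ maps into an affine open set, and $f$ extends. The converse is clear.
\end{proof}

\section{Basic moduli spaces}

Put $\cU\coloneqq\{x_1,\dots,x_n,y,p_y,g\}$, a set of units on $U_0$.

\begin{definition}\label{def:N}
Fix finitely many degrees $d_j\in\bbN$ and \emph{labels} $\lambda_j\colon\cU\to\bbZ$. For a $k$-algebra $\Lambda$ and monic polynomials $q_j\in\Lambda[z]$ of degree $d_j$, put
\[q=\prod_jq_j,\qquad \hL=\varprojlim_r\Lambda[z]/(q^r),\qquad\mu_h=\prod_jq_j^{\lambda_j(h)}\quad(h\in\cU).\]
Let $N(\Lambda)$ be the set of tuples $(q_j,x,y)$, with $x_i,y\in\hL[1/q]$, such that
\[p(x,y)=0,\qquad h(x,y)\in\mu_h\hL^\times\quad\text{for all }h\in\cU.\]
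We write $x_i=\mu_{x_i}u_i$. We allow one of the $q_j$ to be \emph{frozen}, that is, required to equal $z$.
\end{definition}

A point of $N$ over an algebraically closed field $K$ consists of the $q_j$ and, for each root $a$ of $q$, a $K((z-a))$-point $\alpha_a$ of $U_0$, on which the orders of the $h\in\cU$ are prescribed by the labels. We call the $\alpha_a$ its \emph{germs}. If the germs of a point $\eta$ extend to arcs in $Y$, we put $\deg_\eta F\coloneqq\sum_a\ord_{\alpha_a}F$ for $F$ off $U_0$.

\begin{lemma}\label{lem:factor}
Write $d_j=d_j'+d_j''$, and let $N',N''$ be the corresponding functors. Multiplying the polynomials gives an \'etale map to $N$ from the open subset of $N'\times N''$ where $q'$ and $q''$ are coprime.
\end{lemma}
\begin{proof}
Multiplication of coprime monic polynomials is \'etale. Our map is a base change of it, since $\hL=\hL'\times\hL''$ by the Chinese remainder theorem.
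\end{proof}

The following is Drinfeld's argument \cite[\S\S2--3]{Drinfeld}, with poles allowed.

\begin{lemma}\label{lem:finite}
For $r\gg0$ we have $N\simeq N_r\times\bbA^\infty$, where $N_r$ is a scheme of finite type and the coordinates on $\bbA^\infty$ are the coefficients of the $q$-adic digits of $u$ of order at least $2r$. The map from $N_r$ to the affine space of tuples $(q_j,u\bmod q^{2r})$ is quasi-finite.
\end{lemma}
\begin{proof}
Choose $\ell$ with $q^\ell\mu_y\in\Lambda[z]$. Write uniquely $u=\bar u+q^{2r}u'$ and $y=\bar y+q^ry'$, where $u',y'$ have entries in $\hL$, and $\bar u$, $q^\ell\bar y$ are polynomials of degree less than $\deg q^{2r}$, $\deg q^{r+\ell}$. Put $\bar x_i=\mu_{x_i}\bar u_i$. For $r\gg0$ the conditions $h(x,y)\in\mu_h\hL^\times$ involve only $(q_j,\bar u,\bar y)$. Moreover
\[p(x,y)=p(\bar x,\bar y)+q^rp_y(\bar x,\bar y)\,y'+q^{2r-\ell'}\psi(u',y'),\]
where $\psi$ is a polynomial over $\hL$ and $\ell'$ is independent of $r$. So for $r\gg0$ the equation $p=0$ forces $p(\bar x,\bar y)\in q^r\mu_{p_y}\hL$. Given this, it takes the form $y'=y_0+q\psi_1(u',y')$, which has a unique solution $y'$ for each $u'$.

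The conditions we have found on $(q_j,\bar u,\bar y)$ say that certain polynomials are divisible by certain monic ones, and that some of the quotients are invertible modulo $q$. They define a locally closed subscheme $N_r$ of an affine space. For quasi-finiteness take $u'=0$, and note that $p(\bar x,\cdot)$ has finitely many roots in each field $K((z-a))$.
\end{proof}

For a point $\eta\in N$ we define
\[\dim\eta\coloneqq\lim_{r\to\infty}\big(\trdeg_kk(q_j,\,u\bmod q^r)-nr\deg q\big)\in\bbZ\cup\{-\infty\}.\]
The sequence is non-increasing. Let $\eta_r$ be the image of $\eta$ in $N_r$. If $\dim\eta$ is finite then the sequence stabilizes, so by Lemma \ref{lem:finite}
\begin{equation}\label{eq:cylinder}
\overline{\eta}=\overline{\eta_r}\times\bbA^\infty,\qquad\dim\overline{\eta_r}=\dim\eta+2nr\deg q\qquad(r\gg0).
\end{equation}
Closures always carry the reduced structure.

\begin{lemma}\label{lem:dim}
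Suppose the germs $\alpha_a$ of $\eta$ are arcs in $Y$. Let $l$ be the number of distinct roots of $q$, not counting a frozen one. Then
\[\dim\eta\le l-\sum_a\df(\alpha_a)-\deg_\eta G.\]
When the right hand side is finite, equality holds if and only if the $l$ roots are transcendental over $k$, and these roots and the fields of definition of the germs are algebraically independent.
\end{lemma}
\begin{proof}
Over the field generated by the roots, $u\bmod q^r$ is equivalent to a list of truncations of the units $u$ of Lemma \ref{lem:change}, one for each germ. Now apply that lemma and the subadditivity of transcendence degree.
\end{proof}

\begin{lemma}\label{lem:special}
Let $o\in\overline\eta$. Then $\dim o\le\dim\eta$. Suppose that $\dim\eta$ is finite.
\begin{enumerate}
\item If $\dim o$ is finite, then $\cO_{\overline\eta,o}$ is a local ring of a variety over a field, of dimension $\dim\eta-\dim o$.
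\item There is a point of $N$ over a complete discrete valuation ring $V$, with generic point $\eta$ and closed point $o$, such that $q$ splits over $V$.
\item If the germs of $\eta$ are arcs in $Y$, so are those of $o$. Moreover there is $\beta\in\NE(Y)$ with $\deg_\eta F-\deg_oF=\beta\cdot F$ for all $F$ off $U_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequality holds in each $N_r$. Part (1) follows from \eqref{eq:cylinder}, the field being the function field of $\bbA^\infty$.

For (2), take $r\gg0$ and an injective local homomorphism $\cO_{\overline{\eta_r},o_r}\to\kappa[[\epsilon]]$. Enlarge $\kappa$ to contain $k(o)$, and then adjoin one new indeterminate $X_v$ for each coordinate $v$ of $\bbA^\infty$. Send $v$ to $v(o)+\epsilon X_v$. Finally make a finite extension to split $q$.

For (3), $\widehat V$ is a product of rings $V[[z-a]]$, one for each germ of $o$. On each factor we have a map $\Spec V[[z-a]][1/q]\to U_0$. It extends across the roots of $q$ to a wedge, because the germs of $\eta$ are arcs. The boundary of this wedge is the germ of $o$. Now apply Lemma \ref{lem:class}.
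\end{proof}

\begin{definition}\label{def:Z}
Let $P_1,\dots,P_m\in\Sk(U,\bbZ)$, and let $\bd=(d_j)$ assign a natural number to each $E_j$. Let $N(P_1,\dots,P_m;\bd)$ be the scheme $N$ for the following data:
\begin{enumerate}
\item polynomials $z$ (frozen), $z-s_2,\dots,z-s_m$, labelled by $\ord_{\gamma_{P_1}},\dots,\ord_{\gamma_{P_m}}$;
\item for each $j$, a polynomial $q_j$ of degree $d_j$, labelled by $\ord_{E_j}$.
\end{enumerate}
Let $\zeta=\zeta(P_1,\dots,P_m;\bd)$ be the point at which the germs are $\gamma_{P_1},\dots,\gamma_{P_m}$ at the marked points and $\gamma_{E_j}$ at the roots of $q_j$, and at which the roots and germs are independent as in Lemma \ref{lem:dim}. It is unique, because a product of integral $k$-schemes is integral. Let $Z=Z(P_1,\dots,P_m;\bd)$ be its closure.
\end{definition}

By Lemmas \ref{lem:defect} and \ref{lem:dim},
\begin{equation}\label{eq:dimzeta}
\dim\zeta=m-1-\deg_\zeta G.
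\end{equation}
Each root of a $q_j$ contributes one modulus and has defect one, so it does not affect the dimension. We use the same definitions when no polynomial is frozen.

The preimage of $Z$ under the map of Lemma \ref{lem:factor} is the coprime locus of $Z'\times Z''$, as a scheme. Indeed the preimage is \'etale over $Z$, so it is reduced and its generic points lie over $\zeta$. The only point over $\zeta$ is the generic point of $Z'\times Z''$.

\section{Structure constants}

We call $(P_1,\dots,P_m,Q,\beta)$ \emph{admissible} if $\beta\cdot G=0$ and there is a vector $\bd$ of natural numbers with
\begin{equation}\label{eq:adm}
P_1(F)+\dots+P_m(F)+\sum_jd_j\ord_{E_j}F=Q(F)+\beta\cdot F\qquad\text{for all $F$ off $U_0$}.
\end{equation}
Given the $P$'s and $Q$, the vector $\bd$ and the class $\beta$ determine each other. Apply \eqref{eq:adm} to the divisors of the $h\in\cU$. It shows that $N(P_1,\dots,P_m;\bd)$ has a point $o_Q$ at which all roots are zero and the germ is $\gamma_Q$. This point has residue field $\kappa_Q$, and
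\begin{equation}\label{eq:dimo}
\dim o_Q=-Q(G)=\dim\zeta-(m-1).
\end{equation}

\begin{lemma}\label{lem:generic}
Let $f$ be a disk of type $(P_1,P_2,Q,\beta)$ with $\beta\cdot G=0$. After a finite extension of $V$, let $a_1,\dots,a_l\in\fm_V$ be the points other than $0,s$ that $f$ maps outside $U_0$. Then $f_0$ and $f_s$ are generic of contact $P_1$ and $P_2$, and each $f_{a_i}$ lies over some $\gamma_{E_j}$. Moreover $s,a_1,\dots,a_l$ and these germs are independent.
\end{lemma}
\begin{proof}
Take the polynomials $z$ (frozen), $z-s$ and $z-a_i$, labelled by the orders of the germs of $f$. Then $\widehat V=V[[z]]$. For $h\in\cU$ the functions $f^*h$ and $\mu_h$ have the same divisor, so $f$ is a $V$-point of $N$. Let $\eta$ and $o$ be its generic and closed points. We have $\dim o=-Q(G)$, and $\eta\neq o$ because $s\ne0$. By Lemma \ref{lem:class}, $\deg_\eta G=Q(G)$. So Lemmas \ref{lem:special}(1) and \ref{lem:dim} give
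\[1\le\dim\eta-\dim o\le1+l-\df(f_0)-\df(f_s)-\sum_i\df(f_{a_i}).\]
By Lemma \ref{lem:defect} the right hand side is at most $1$. So all the inequalities are equalities, which is the assertion.
\end{proof}

\begin{proposition}\label{prop:mult}
If $(P_1,P_2,Q,\beta)$ is not admissible then $\chi(P_1,P_2,Q,\beta)=0$. Otherwise put $Z=Z(P_1,P_2;\bd)$. Then
\[\chi(P_1,P_2,Q,\beta)=\length\cO_{Z,o_Q}/(s_2),\]
which we read as zero if $o_Q\notin Z$. This number is positive if and only if a disk of this type exists.
\end{proposition}
\begin{proof}
Let $f$ be a disk of this type with $\beta\cdot G=0$. By Lemma \ref{lem:generic} and Weierstrass preparation,
\[f^*E_j=\dv\big(z^{P_1(E_j)}(z-s)^{P_2(E_j)}q_j\big)\]
for a unique monic $q_j\in V[z]$ that reduces to a power of $z$. By Lemma \ref{lem:class} the type is admissible, with $d_j=\deg q_j$. By Lemma \ref{lem:generic} again, $f$ is a $V$-point of $N(P_1,P_2;\bd)$ with generic point $\zeta$ and closed point $o_Q$. Conversely, such a $V$-point extends to a wedge as in the proof of Lemma \ref{lem:special}(3). This wedge is a disk, of class $\beta$ by \eqref{eq:adm}.

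Thus disks over $V$ are the same as injective local homomorphisms $\cO_{Z,o_Q}\to V$. By \eqref{eq:dimo} and Lemma \ref{lem:special}(1), the source is a one-dimensional local ring of a variety. Let $V_1,\dots,V_c$ be the completed local rings of its normalization at the maximal ideals. Every disk is pulled back from exactly one $V_i$, in exactly one way. So the $V_i$ are the primitive disks. Finally, $\sum_i\ord_{V_i}(s_2)[\kappa_{V_i}:\kappa_Q]$ is the stated length, by \cite[Example 1.2.3]{Fulton}.
\end{proof}

\begin{lemma}\label{lem:zero}
$\chi(P_1,P_2,Q,0)$ is $1$ if $Q=P_1+P_2$ in $\bbN^I$, and $0$ otherwise. Moreover $\chi(P,0,Q,\beta)=0$ for $\beta\ne0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:class}, a disk of class zero has $Q=P_1+P_2$ and extends over the closed point. Take \'etale coordinates $w_1,\dots,w_n$ at the center of $\gamma_Q$, the first few of which cut out the components $D_i$ through that point. For those $i$ write $f^*w_i=z^{P_1(D_i)}(z-s)^{P_2(D_i)}v_i$, with $v_i\in V[[z]]^\times$. For the others put $v_i=f^*w_i$.

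The coefficients of the $v_i$ reduce to a separating transcendence basis of $\kappa_Q$. They therefore determine a lift $\kappa_Q\to V$. Since $w$ is \'etale, the same formulas define a disk over $\kappa_Q[[s]]$, and $f$ is pulled back from it. So this is the only primitive disk, and its weight is $1$.

For the last statement, take a disk of type $(P,0,Q,\beta)$ with $\beta\cdot G=0$. Then $f(s)\in U_0$, so we can repeat the proof of Lemma \ref{lem:generic} without the polynomial $z-s$. We get $\dim\eta\le\dim o$, hence $\eta=o$. So $\beta\cdot F=0$ for all $F$ off $U_0$, and $\beta=0$.
\end{proof}

\section{Associativity and finite generation}

Suppose $(P_1,P_2,P',\beta')$ is admissible, with vector $\be\le\bd$. Consider the closed subscheme of $N(P_1,\dots,P_m;\bd)$ where $s_2=0$ and each $q_j$ is divisible by $z^{e_j}$. By \eqref{eq:adm} and Definition \ref{def:N}, it is exactly $N(P',P_3,\dots,P_m;\bd-\be)$.

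\begin{proposition}\label{prop:collide}
Let $Z=Z(P_1,\dots,P_m;\bd)$ with $m\ge2$. The generic points $\eta$ of the divisor $\{s_2=0\}\subset Z$ that satisfy $\deg_\eta G=\deg_\zeta G$ are exactly the points
\[\zeta(P',P_3,\dots,P_m;\bd-\be),\]
where $(P',\beta')$ runs over the pairs with $\chi(P_1,P_2,P',\beta')\neq0$ and $\be\le\bd$. At such a point
\[\length\cO_{Z,\eta}/(s_2)=\chi(P_1,P_2,P',\beta').\]
\end{proposition}
\begin{proof}
Take such an $\eta$. Split each polynomial at $\eta$ into a power of $z$ and a factor prime to $z$. By Lemma \ref{lem:factor}, $\eta$ lifts to a point of a product $Z'\times Z''$, where $Z'$ carries the roots that vanish at $\eta$. Say these are $m'\ge2$ marked points and $e_j$ roots of $q_j$. The function $s_2$ is pulled back from $Z'$. So the lift is the generic point of $\overline{o}\times Z''$, where $o$ is a generic point of $\{s_2=0\}\subset Z'$.

The point $o$ has a single germ $\alpha$, at $z=0$. It is an arc by Lemma \ref{lem:special}(3). By hypothesis $\ord_\alpha G=\deg_{\zeta'}G$, where $\zeta'$ is the generic point of $Z'$. By Lemma \ref{lem:change} and \eqref{eq:dimzeta}, the equality $\dim o=\dim\zeta'-1$ reads
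\[-\df(\alpha)=m'-2.\]
Hence $m'=2$, and by Lemma \ref{lem:defect} $\alpha$ is generic of some contact $P'$. Lemma \ref{lem:special}(3) gives a class $\beta'$ such that $(P_1,P_2,P',\beta')$ is admissible with vector $\be$. So $o=o_{P'}$, and $\eta$ is the stated point.

The length of the quotient by $s_2$ at a generic point of $\{s_2=0\}$ is unchanged by \'etale pullback, and by taking a product with the integral $k$-scheme $Z''$. So it equals $\chi(P_1,P_2,P',\beta')$, by Proposition \ref{prop:mult}. Conversely, if this constant is non-zero then $o_{P'}$ is a generic point of $\{s_2=0\}\subset Z'$, and the same product produces $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The structure constants are non-negative integers by Proposition \ref{prop:mult}. Applied to the $D_i$, equation \eqref{eq:adm} determines $Q$ from $P_1,P_2,\beta$. So \eqref{eq:product} is a finite sum modulo $\fa_m$. The substitution $z\mapsto z+s$ exchanges the roles of the marked points and preserves the boundary and the weight of a disk. So the product is commutative. By Lemma \ref{lem:zero}, $\theta_0$ is a unit element and $A/\fa_1A$ is the Stanley--Reisner ring.

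For associativity it is enough to show that the coefficient of $t^\beta\theta_Q$ in $(\theta_{P_1}\theta_{P_2})\theta_{P_3}$, namely
\begin{equation}\label{eq:assoc}
\sum_{P',\ \beta'+\beta''=\beta}\chi(P_1,P_2,P',\beta')\,\chi(P',P_3,Q,\beta''),
\end{equation}
is symmetric in $P_2$ and $P_3$. The sum vanishes unless $(P_1,P_2,P_3,Q,\beta)$ is admissible. So assume it is, and put $Z=Z(P_1,P_2,P_3;\bd)$.

Let $\eta$ be a generic point of $\{s_2=0\}\subset Z$ whose closure contains $o_Q$. By Lemma \ref{lem:special}(3), both $\deg_\zeta G-\deg_\eta G$ and $\deg_\eta G-Q(G)$ are degrees of $G$ on effective classes. Their sum is $\beta\cdot G=0$. As $G$ is nef or anti-nef, both vanish, and Proposition \ref{prop:collide} applies to $\eta$. Together with Proposition \ref{prop:mult}, it shows that these $\eta$ correspond to the non-zero terms of \eqref{eq:assoc}, and that the sum equals
\[\sum_\eta\length\big(\cO_{Z,\eta}/(s_2)\big)\cdot\length\big(\cO_{\overline\eta,o_Q}/(s_3)\big).\]
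If $o_Q\notin Z$ this is zero. Otherwise $\cO_{Z,o_Q}$ is a two-dimensional local ring of a variety. As $s_3$ does not vanish at any $\eta$, the pair $(s_2,s_3)$ is a system of parameters. By the associativity formula for multiplicities \cite{Lech}, the sum is the Hilbert--Samuel multiplicity of the ideal $(s_2,s_3)$. This is symmetric, as required.

Finally, the $\theta_{e_i}$ generate $A/\fa_1A$, and $\fa_1$ is nilpotent modulo $\fa_m$. So they generate $A/\fa_mA$.
\end{proof}

\section{Change of snc compactification}

\begin{proposition}\label{prop:model}
Let $(\tY,\tD,\widetilde W)$ also satisfy Assumption \ref{ass:main}. Let $b\colon\tY\to Y$ be a birational morphism over $S$ with $K_{\tY}+\tD-\widetilde W=b^*(K_Y+D-W)$, which induces a bijection between the prime divisors of $\tY\setminus\tD$ and those of $U$. Then the two skeleta have the same integer points, and
\[\chi(P_1,P_2,Q,\beta)=\sum_{b_*\tilde\beta=\beta}\chi(P_1,P_2,Q,\tilde\beta).\]
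If a term on the right is non-zero, then $\tilde\beta\cdot F=P_1(F)+P_2(F)-Q(F)$ for every $b$-exceptional divisor $F$.
\end{proposition}
\begin{proof}
Use the same $U_0$ for both pairs. Arcs and wedges lift uniquely to $\tY$, by properness. Lemma \ref{lem:change} shows that the defect of an arc is the same on both. So by Lemma \ref{lem:defect} the arcs $\gamma_P$ are the same. The arcs $\gamma_{E_j}$ are the same by hypothesis. By Lemma \ref{lem:generic}, the two pairs therefore have the same disks with $\beta\cdot G=0$. The last statement follows from \eqref{eq:adm}, since $F$ is supported on $\tD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
The prime divisors of $U$ are the divisorial valuations centered on $U'$ along which $\omega$ has order zero. Indeed, as $U'$ is canonical, $\omega$ vanishes along any divisor over $U'$ that does not appear on the resolution. This set does not depend on $Y$. Any two resolutions are dominated by a third, so the independence follows from Proposition \ref{prop:model}, once we know that the sums are finite.

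Let $Y''$ be a normal compactification of $U'$ whose boundary is the support of an effective ample divisor. Choose a log resolution $\tY\to Y''$ that dominates $Y$ and is a composition of blowups with centers over a locus of codimension two. Define $\tD$ as in Example \ref{ex:affine}. A large multiple of the pulled back boundary, minus an effective exceptional divisor, is ample on $\tY$. Write this ample divisor as $\widetilde H=F-E$, where $F$ is supported on $\tD$, and $E\ge0$ has no component in $\tD$.

Essential components lie over $Y''\setminus U'$, so we may assume $F$ has positive coefficients on them. As $E+\tD$ has snc support, $Q(E)=0$ for all $Q$. So Lemma \ref{lem:class} gives $\beta\cdot E\ge0$ for the class $\beta$ of any disk in $\tY$, and
\begin{equation}\label{eq:convex}
\beta\cdot\widetilde H\le\beta\cdot F=P_1(F)+P_2(F)-Q(F).
\end{equation}
Given $P_1,P_2$, this leaves finitely many pairs $(Q,\beta)$. With Lemma \ref{lem:zero} it also shows that $\prod_i\theta_{e_i}^{P(\tD_i)}$ equals $\theta_P$ plus a combination of $\theta_Q$ with $Q(F)<P(F)$. By induction on $P(F)$, the $\theta_{e_i}$ generate the algebra of $\tY$. By Proposition \ref{prop:model}, $A$ is a base change of that algebra.
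\end{proof}

\section{Comparison with toric tails}\label{sec:compare}

In this section we assume the hypotheses of Theorem \ref{thm:compare}. Let $\omega$ be a section of $K_Y+D$ with zero divisor $W$. The disks of \cite{KWY} have a special boundary, a monomial arc, of which only the leading coefficients are generic. The next lemma shows that this is generic enough.

\begin{lemma}\label{lem:rigid}
Let $f$ be a wedge over $\kappa[[\epsilon]]$ with $f^{-1}(D)\subset\{z=0\}$. Let $\partial_1,\dots,\partial_n$ be $k$-derivations of $\kappa[[z]]$, which preserve the ideal $(z)$ if $f^{-1}(D)\ne\emptyset$. Suppose $\bar f^*\omega(\partial_1,\dots,\partial_n)$ is a unit of $\kappa[[z]]$. Then $f$ extends over the closed point, and there is $a\in\epsilon\kappa[[\epsilon]]$ such that $f^*F=\ord_{\bar f}(F)\cdot\{z=a\}$ for every divisor $F$ on $Y$.
\end{lemma}
\begin{proof}
The hypothesis implies that $\bar f$ is dominant. Extend the $\partial_i$ coefficientwise to $\kappa[[z]][[\epsilon]]$, and put $\partial_0=\partial/\partial\epsilon$. Each $\partial_i$ gives a section of $f^*T_Y(-\log D)$. So the minors $\Delta_i=f^*\omega(\partial_0,\dots,\widehat{\partial_i},\dots,\partial_n)$ are regular away from the closed point, and hence lie in $\kappa[[z,\epsilon]]$. By hypothesis $\Delta_0$ is a unit.

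By Cramer's rule the derivation $\partial=\sum_i(-1)^i(\Delta_i/\Delta_0)\partial_i$ kills $f^*k(Y)$. Since $\partial\epsilon=1$, Taylor's formula gives $\kappa[[z,\epsilon]]=B[[\epsilon]]$, where $B=\ker\partial$ maps isomorphically onto $\kappa[[z]]$. Then $f^*k(Y)\subset\Frac B$, so $f$ factors through $\Spec B$. A uniformizer of $B$ is a unit times some $z-a$.
\end{proof}

We now recall the count of \cite{KWY}. Fix a maximal cone $\sigma\ni Q$, and let $x_1,\dots,x_n$ be local equations of the components of $D$ through the corresponding zero stratum. We use these coordinates in Section \ref{sec:arcs}, and write $Q=(Q_1,\dots,Q_n)$. Let $\tau$ be the Berkovich retraction. Then $x$ identifies $\tau^{-1}(\sigma^\circ)$ with a punctured polydisk in a torus, and we use this to glue on the toric end.

Subdivide $\sigma$ so that $Q$ lies on a ray, the walls of \cite[Proposition 5.14]{KWY} for $\beta$ meet the interior of no maximal cone, and the local equation of each $E_j$ has a single dominant monomial on each such interior. Choose a general point $\nu$ of a maximal cone containing $Q$, close to the ray of $Q$. Let $\Bbbk$ be the completed algebraic closure of the residue field of the Berkovich point $\nu$. The values $c_i\in\Bbbk$ of the $x_i$ are algebraically independent over $k$.

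Let $s$ be a geometric point over the Gauss point of radius $\rho<1$ on the line over $\Bbbk$. We take the fibre of $\Phi$ over the curve $(\bbP^1;0,s,1,\infty)$ and the point $c$. Its maps with irreducible domain form a set $\cF_\rho$. They are the analytic maps $f$ from the closed unit disk to $Y$, of class $\beta$, such that:
\begin{enumerate}
\item $f$ meets $D$ only at $0$ and $s$, with contact $P_1$ and $P_2$;
\item $f$ maps the circle $|z|=1$ into $\tau^{-1}(\nu)$, and $f(1)=c$;
\item each $z^{-Q_i}f^*x_i$ extends from the circle to a unit on $1\le|z|\le\infty$.
\end{enumerate}
If $U$ contains no complete rational curves, the structure constant of \cite{KWY} is the cardinality of $\cF_\rho$. By \cite[Proposition 14.1]{KWY} and the choice of $\nu$, a map satisfying (1)--(3) has $\deg f^*F=Q(F)+[f]\cdot F$ for $F$ off $U_0$. So its class is computed by the formula of Lemma \ref{lem:class}.

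\begin{proof}[Proof of Theorem \ref{thm:compare}]
We show that $\#\cF_\rho=\chi(P_1,P_2,Q,\beta)$ for small $\rho$. By \cite[Lemmas 9.11 and 10.5]{KWY}, a member of $\cF_\rho$ is transverse to the $E_j$ and avoids any given subset of codimension two, on a toric blowup where $P_1,P_2$ are divisorial. So both numbers vanish unless the type is admissible, which we now assume.

Put $Z=Z(P_1,P_2;\bd)=Z_r\times\bbA^\infty$ with $r\gg0$. We extend scalars to $\Bbbk$ and write $s=s_2$. Let $\gamma$ be the arc through the polydisk with $\gamma^*x_i=c_iz^{Q_i}$. It induces the same valuation on $k(Y)$ as $\gamma_Q$, so it is a point of $N$ in the closure of $o_Q$. Near $\gamma$, let $\cT\subset Z_r\times\{0\}$ be the subscheme defined by
\[\bar u_i=c_i/\mu_{x_i}(1),\qquad i=1,\dots,n.\]
This is the algebraic form of (2) and (3). By \eqref{eq:cylinder} and \eqref{eq:dimo} it consists of $\dim Z_r-1$ scalar equations, since $Q(G)=0$. Choose $k$-derivations $\partial_i$ of $\Bbbk$ with $\partial_ic_j=\delta_{ij}c_j$, and let them act on coefficients of power series. Then $\gamma^*\omega(\partial_1,\dots,\partial_n)$ is a unit.

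\emph{Step 1: the divisor $s=0$ near $\gamma$.} If $\gamma\notin Z$ then $\chi=0$ and $\cT$ has no branches at $\gamma$, and we pass to Step 4. Otherwise take a formal branch of $\{s=0\}\subset Z_r$ at $\gamma$. As $G$ is principal, Proposition \ref{prop:collide} shows that it lies on the closure of some $\zeta(P';\bd-\be)$. Apply the construction of Lemma \ref{lem:special}(2) to the complete local ring of the branch. This gives a wedge with generic point $\zeta(P';\bd-\be)$ and boundary $\gamma$.

By Lemma \ref{lem:rigid}, $P'=Q$, $\be=\bd$, and the wedge extends over the closed point. Since $x$ is \'etale at the center of $\gamma$, the wedge is then given by a universal formula in $u$. Hence there is only one branch. It is smooth, the coefficients of $\bar u$ are coordinates on it, and its generic point lies over $o_Q$. By Proposition \ref{prop:mult} and \cite{Lech}, $s$ and the equations of $\cT$ form a system of parameters of multiplicity $\chi$ at $\gamma$. Computing this multiplicity in the other order gives
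\begin{equation}\label{eq:branches}
\chi=\sum_{T}m_T\ord_T(s).
\end{equation}
Here $T$ runs over the branches of the curve $\cT$ at $\gamma$, and $m_T$ is the multiplicity of the equations of $\cT$ along $T$.

\emph{Step 2: each branch is a family of disks.} Parameterize $T$ by $V=\Bbbk[[\epsilon]]$, with $s$ a power of $\epsilon$. By Lemma \ref{lem:special}(3) it gives a wedge $f$ with boundary $\gamma$. Put $\Delta=f^*\omega(\partial_1,\dots,\partial_n)\in V[[z]][1/q]$.

The generic point of $T$ is a specialization of $\zeta$. So by Lemma \ref{lem:special}(2), the germ $f_a$ at any root $a$ of $q$ is the boundary of a wedge $f^a$, after a field extension. The germs of $f^a$ outside $U_0$ are germs of $\zeta$, one for each time that $a$ occurs as a root of $q$. Thus $f^a$ misses $D$ if $a\ne0,s$. If $a$ is $0$ or $s$, it meets $D$ along one section, which we translate to the origin.

On the germ at $a$ we have $\partial_i=\partial_i^a-(\partial_ia)\partial_z$, where $\partial_i^a$ acts on the coefficients of series in $z-a$. If $a$ is $0$ or $s$ then $\partial_ia=0$, so $\Delta$ is regular at $a$. Suppose $\Delta$ has a pole at another root $a$. Then one of the functions
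\[f_a^*\omega(\partial_1^a,\dots,(z-a)\partial_z,\dots,\partial_n^a),\]
all of which are regular, is a unit. By Lemma \ref{lem:rigid}, $f^a$ extends over the closed point. So $f(a)\in U$, and there is no pole after all.

Thus $\Delta\in V[[z]]$. It is a unit, because it is one modulo $\epsilon$. Now Lemma \ref{lem:rigid} applies to every $f^a$, with the derivations $\partial_i$. It shows that the roots of $q$ are simple, and that each germ $f_a$ induces the same valuation on $k(Y)$ as the corresponding germ of $\zeta$.

\emph{Step 3: $m_T=1$.} It is enough to show that the fibre of $s\colon\cT\to\bbA^1$ has no non-zero tangent vector $\delta$ at the generic point of $T$. We make a finite extension of $V$ to split $q$. By Step 2, every function on $U_0$ has constant order along each root of $q$, over the strict henselization of $Z$ at this point. As $Z$ is reduced, $\delta$ therefore deforms each germ as an arc in $Y$ with constant orders of contact.

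Put $v_i=\delta\log(\mu_{x_i}u_i)$. By the equations of $\cT$, $qv_i$ is a polynomial of degree at most $\deg q$ that vanishes at $z=1$. By the previous paragraph, the vector field along $f$ on which $d\log x_i$ takes the value $v_i$ is a regular section of $f^*T_Y(-\log D)$ on the open disk. Since $\Delta$ is a unit, the $\partial_j$ give a frame of this bundle. So
\[v_i=\sum_jh_j\,\partial_j\log f^*x_i,\qquad h_j\in V[[z]]\otimes_V\Frac V.\]
If $h\ne0$, scale $\delta$ so that $h$ is integral with non-zero reduction. The matrix $(\partial_j\log f^*x_i)$ reduces to the identity, so $v$ and $h$ have the same reduction. This reduction is both a power series in $z$ and a polynomial in $1/z$ vanishing at $z=1$. So it is zero, a contradiction.

Hence $v=0$, and $\delta$ fixes $x$ and $y$ as functions of $z$. It fixes each root of $q_j$ too, since that root is a simple zero of the pullback of an equation of $E_j$. So $\delta=0$.

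\emph{Step 4: the branches give $\cF_\rho$.} On a branch $T$ the series $q^\ell y\in\Bbbk[[\epsilon,z]]$ is algebraic, hence convergent. So for small $\epsilon$, $f$ is an analytic map on a fixed disk $|z|\le\rho_0$. On the circle $|z|=\rho_0$ it is close to $\gamma$, and so lands in the punctured polydisk. The formula $x_i=\mu_{x_i}u_i$ extends it to the unit disk. By Step 2 the result satisfies (1)--(3), and its class is $\beta$ by \eqref{eq:adm}. So for small $\rho$ the branch gives $\ord_T(s)$ elements of $\cF_\rho$. Distinct points of $\cT$ give distinct maps.

Conversely, let $f\in\cF_\rho$. By the transversality recalled above, its germs are specializations of those of $\zeta$, with the same orders along all divisors off $U_0$. So $f$ defines a point of $Z$, which determines $f$. By (2) and (3), $f^*x_i$ is the rational function $c_i\mu_{x_i}/\mu_{x_i}(1)$, so this point satisfies the equations of $\cT$.

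The half-line $\nu+\bbR_{\ge0}Q$ meets no wall. By \cite[Proposition 5.14]{KWY}, $f$ therefore maps the annulus $\rho<|z|\le1$ into the preimage of this half-line under $\tau$, which misses the $E_j$. So all roots of $q$ have norm at most $\rho$. As $\rho\to0$, the maps $f$ tend to $\gamma$ uniformly on the unit circle. By the maximum principle the coefficients of $q^\ell y$ converge, so the points of $\cT$ tend to $\gamma$. For small $\rho$ they thus lie on the branches $T$. Now \eqref{eq:branches} and Step 3 give $\#\cF_\rho=\chi$.
\end{proof}

\section{Geometry of the mirror family}

We show directly, without a scattering diagram, that the family smooths the double locus of its central fibre.

\begin{lemma}\label{lem:node}
Let $C=D_1\cap\dots\cap D_{n-1}\simeq\bbP^1$ be an intersection of essential components. Suppose it meets exactly two further components $D_+,D_-$ of $D$, both essential. Put
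\[P_\pm=e_\pm+l\sum_{i<n}e_i,\qquad Q=\sum_{i<n}(2l-C\cdot D_i)e_i.\]
For $l\gg0$ we have $\theta_{P_+}\theta_{P_-}\equiv\chi\,t^{[C]}\theta_Q$ modulo $\fa_{C\cdot H+1}$, with $\chi>0$.
\end{lemma}
\begin{proof}
Let $f$ be a disk contributing to this product, of class $\beta$ with $\beta\cdot H\le C\cdot H$. Let $\tilde f\colon X\to Y$ resolve it. For a globally generated line bundle $L$ on $Y$, trivialize $f^*L$. The sections of $L$ then generate an ideal $\fb_L\subset V[[z]]$ with $\tilde f^*L=\fb_L\cO_X$. By Lemma \ref{lem:class} its image in $\kappa_V[[z]]$ is $(z^{\beta\cdot L})$.

For $i<n$ write $\cO(D_i)=L_i\otimes M_i^{-1}$, with $L_i,M_i$ globally generated. If $v$ is the valuation of an exceptional curve of $X$, the coefficient of that curve in $\tilde f^*D_i$ is
\[l\,v(z(z-s))-v(\fb_{L_i})+v(\fb_{M_i}).\]
Let $\varpi$ be a uniformizer of $V$. The chain of exceptional curves joining $\Gamma_0$ to the section $z=0$ consists of valuations that are monomial in $(\varpi,z)$. For these $v(\fb_{L_i})\le(\beta\cdot L_i)\,v(z)$. There are finitely many possible $\beta$, so for $l\gg0$ this chain maps into $C$. The same holds for the chain joining $\Gamma_0$ to the section $z=s$. The union of the two chains is connected, and its image contains both points $C\cap D_\pm$. So $\beta-[C]$ is effective. Hence $\beta=[C]$, and by \eqref{eq:adm} the output is $Q$.

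By Proposition \ref{prop:mult} it remains to construct one such disk. Let $X$ be the blowup of the closed point of $\Spec\kappa_Q[[s,z]]$. Write $X_0=\{s=0\}=\Gamma_0+\Gamma$, and let $\sigma_+,\sigma_-$ be the strict transforms of $z=0$ and $z=s$. Map $\Gamma_0$ to $Y$ by $\gamma_Q$. Map $\Gamma$ isomorphically onto $C\otimes\kappa_Q$, sending the node to the center of $\gamma_Q$ and $\Gamma\cap\sigma_\pm$ to $C\cap D_\pm$. This gives $f_0\colon X_0\to Y$. Define divisors on $X$ by
\[F_\pm=\sigma_\pm,\qquad F_i=l(\sigma_++\sigma_-)+Q(D_i)\,\Gamma\quad(i<n),\]
and $F_i=0$ for the other $i\in I$. Then $F_i\cdot\Gamma=D_i\cdot C$ for all $i$, and $F_i|_{X_0}\simeq f_0^*D_i$ as line bundles with a section.

So $f_0$ lifts, over $X_0$, the map $X\to[\bbA^I/\bbG_m^I]$ given by the $F_i$, along the smooth map $Y\to[\bbA^I/\bbG_m^I]$. The relative tangent bundle $T_Y(-\log D)$ is trivial on $C$, being an extension of trivial bundles. Hence $H^1(X_0,f_0^*T_Y(-\log D))=0$, and the lift extends to all orders in $s$. By Grothendieck's existence theorem it comes from a morphism $X\to Y$ that pulls $D_i$ back to $F_i$. This is the required disk.
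\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibres}]
By Theorem \ref{thm:main}, the central fibre is the same Stanley--Reisner scheme as in \cite{KWY}. It is Gorenstein, $K$-trivial and semi-log-canonical by \cite[Lemma 17.1, Theorem 17.4 and the proof of Proposition 17.2]{KWY}, which rest on \cite{KX}. These properties pass from the central fibre to the other fibres of a flat family that is projective over a local base, or contracted to its central fibre by a $\bbG_m$-action; see \cite[\S17.2]{KWY}. We exhibit such families.

Let $\Bbbk$ be an algebraically closed field containing $R$. The map $t^\beta\mapsto t^\beta\epsilon^{\beta\cdot H}$ embeds $\widehat R$ in $\Bbbk[[\epsilon]]$, so we may compute the generic fibre over $\Bbbk((\epsilon))$. In Example \ref{ex:CYD} this gives a projective family over $\Bbbk[[\epsilon]]$.

In Example \ref{ex:affine}, any fibre for $Y$ is also a fibre for the model $\tY$ in the proof of Theorem \ref{thm:affine}. Multiply each term of its multiplication table by $\epsilon^{\beta\cdot F}$. By \eqref{eq:convex} this gives a flat family over the affine line, positively graded by $\deg\theta_P=P(F)$ and $\deg\epsilon=1$. It degenerates the given fibre to the Stanley--Reisner scheme of $\tY$.

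It remains to show that the generic fibre is regular in codimension one. This is unchanged by a morphism $b$ as in Proposition \ref{prop:model}. To see it, take an ample divisor upstairs that differs from the pullback of one downstairs by an exceptional divisor. By the last statement of that proposition, the two algebras over $\Bbbk((\epsilon))$ then differ by rescaling the theta functions, once $\Bbbk$ is large enough. Passing through a common resolution, we may thus replace $Y$ by the almost minimal model of \cite[Proposition 3.12]{KWY}. Blowing up strata preserves almost minimality. By \cite[Definition-Lemma 3.11]{KWY}, Lemma \ref{lem:node} now applies to every essential one-dimensional stratum.

In Example \ref{ex:CYD} let $B=A\otimes_R\Bbbk[[\epsilon]]$. In Example \ref{ex:affine} choose $\tY$ to dominate the new model. Let $B$ be the Rees algebra of $A\otimes_R\Bbbk[[\epsilon]]$ for the filtration by $P(F)$, which is multiplicative by \eqref{eq:convex}. In both cases $B$ is positively graded, and each graded piece is free of finite rank over $\Bbbk[[\epsilon]]$. The scheme $\Spec B/\epsilon B$ is a reduced union of normal toric varieties, one for each maximal cone of $\Sigma$. In particular $B$ is finitely generated, by Nakayama's lemma.

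Suppose the singular locus of $\Spec B[1/\epsilon]$ has a component of codimension one. That component is a cone. So its closure meets the central fibre, along a divisor of singular points. Such a divisor is the intersection of two components, and corresponds to a one-dimensional stratum $C$.

At the generic point of this divisor the central fibre has a node, with coordinates $\theta_{P_+}$ and $\theta_{P_-}$, and $\theta_Q$ is a unit. By Lemma \ref{lem:node}, $\theta_{P_+}\theta_{P_-}$ is a unit times $\epsilon^{C\cdot H}$ in the two-dimensional local ring of $\Spec B$ at this point. So the completion of that ring has the form $K[[X_+,X_-,\epsilon]]/(X_+X_--\epsilon^{C\cdot H})$, which is regular where $\epsilon\ne0$. This is a contradiction. Hence the generic fibre is regular in codimension one. Being semi-log-canonical, it is normal and log canonical.
\end{proof}

\end{document}
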